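\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\sgn}{\operatorname{sgn}}

\title[Rigidity of Scherk towers]{Rigidity of Scherk towers and minimal surfaces of least area in the three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for all large $g$ the Lawson surface $\xi_{g,1}$ is the unique minimal surface of genus $g$ and least area in the three-sphere. We also prove that the Lawson surfaces are the only embedded minimal surfaces near a union of two distinct great spheres. No symmetry is assumed. Both results rest on the fact that the scale of a Scherk tower, unlike that of a helicoid, is conserved along its axis.
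\end{abstract}

\maketitle

\section{Introduction}

In this article we characterize Lawson's minimal surfaces $\xi_{g,1}\subset S^3$ of large genus \cite{La} by their area alone:

\begin{theorem}\label{Main}
For every $\epsilon>0$ there is $g_0$ so that every closed, connected, immersed minimal surface in $S^3$ of genus $g\ge g_0$ and area at most $8\pi-\epsilon/g$ is congruent to $\xi_{g,1}$.
\end{theorem}

Heller, Heller and Traizet \cite{HHT} proved that $|\xi_{g,1}|=8\pi-(4\pi\log 2)/g+O(g^{-2})$. We therefore obtain:

\begin{corollary}\label{Least}
For all large $g$, every closed minimal surface of genus $g$ in $S^3$ has area at least $|\xi_{g,1}|$. Equality holds only for surfaces congruent to $\xi_{g,1}$.
\end{corollary}

Kusner \cite{Ku} conjectured that $\xi_{g,1}$ minimizes the Willmore energy among surfaces of genus $g$. The Willmore energy of a minimal surface is its area, so Corollary \ref{Least} is this conjecture for minimal surfaces of large genus. To our knowledge, the only positive genus for which this was known is $g=1$, by the theorems of Marques--Neves \cite{MN} and Brendle \cite{Br}. Kuwert, Li and Sch\"atzle \cite{KLS} showed that the least Willmore energy tends to $8\pi$ as $g\to\infty$. There are many competitors, among them the doublings of the equator in \cite{Ka2} and the surfaces of area less than $8\pi$ in \cite{KKMS}.

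One half of the proof is the following theorem, which has no hypothesis on the area deficit.

\begin{theorem}\label{Cross}
Let $\Sigma_k\subset S^3$ be closed embedded minimal surfaces converging as varifolds to the union of two distinct great spheres. Then the spheres are orthogonal, and for large $k$ the surface $\Sigma_k$ is congruent to some $\xi_{g,1}$.
\end{theorem}

This answers, for two spheres, the uniqueness question for desingularizations raised by Kapouleas \cite[Section 4]{Ka1}. The earlier characterizations of Lawson surfaces of higher genus, in \cite{KW}, \cite{KLW} and \cite{G2}, assume a large symmetry group.

Our starting point is the work of Kleene \cite{Kl}, who showed that the scale of a helicoid can be prescribed almost freely along its axis, and who suggested that the same might be done with Scherk towers. For the surfaces considered here the opposite is true. The flux along the axis of a tower falls short of that of two planes by a fixed multiple of the scale, and flux is conserved. We use this law first to show that all handles have nearly the same size, and then, in linearized form, to show that they have exactly the same size. A version of it survives when the angle between the spheres tends to zero, and this controls the genus of doublings.

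An essential input is the recent classification by Bi \cite{Bi} of minimal surfaces in $\R^3$ with the area growth of two planes, which extends the work of Meeks and Wolf \cite{MW}. Our treatment of Jacobi fields on a tower follows Montiel and Ros \cite{MR}. Balancing formulas for towers are discussed in \cite{Ka1}, and forces between catenoidal necks in \cite{Tr}. The number $g_0$ is not effective. We do not treat Kusner's conjecture for surfaces that are not minimal, nor the question in \cite{Kl} about singularities in a punctured ball.

\section{Preliminaries}

\subsection{Basic notation and conventions}
Throughout, $\Sigma=\Sigma_k$ is a sequence of closed, connected, embedded minimal surfaces in the unit sphere $S^3\subset\R^4$ with $\limsup|\Sigma_k|\le8\pi$. We usually omit the index $k$, and we pass to subsequences without comment. We write $a\lesssim b$ when $a\le Cb$ for large $k$, with $C$ independent of $k$.

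The unit normal, second fundamental form and area measure of $\Sigma$ are $\nu$, $A$ and $\mu$. Balls in $S^3$, disks in a great sphere, and tubes about a curve are written $B_r$, $D_r$ and $U_r$. A \emph{cross} is a union of two distinct great spheres. Its \emph{axis} is their intersection, and its \emph{half-angle} lies in $(0,\pi/4]$.

Linear functions satisfy $\Delta f=-2f$ on $\Sigma$, and hence the mean value and Caccioppoli inequalities. We use these freely, as well as Allard's compactness and regularity theorems and the Calder\'on--Zygmund estimates. We also use the \emph{strong constancy lemma} (\cite{Al}, \cite[Lemma 4.3]{DDG}): if $N_k\ge0$ and $b_k$ are bounded in $L^1$ of a disk, $F_k\to0$ in $L^1$, and $\nabla N_k=\Div F_k+b_k$, then $N_k$ is precompact in $L^1_{loc}$.

\subsection{Area ratios and blowups}
For $x\in S^3$ and $0<r\le1$ set
\[
\Theta(x,r)=\frac1{\pi\sin^2r}\int_{\Sigma\cap B_r(x)}x\cdot y\,d\mu(y),\qquad \delta(x,r)=2-\Theta(x,r).
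\]
With $f(y)=x\cdot y$ we have $\Div\big(\nabla f/(1-f)\big)=1-(x\cdot\nu)^2/(1-f)^2$. Integrating this outside $B_r(x)$, and the same identity for $-x$ inside, gives the following form of the Li--Yau inequality \cite{LY}:
\begin{equation}\label{LiYau}
|\Sigma|-4\pi\Theta(x,r)=\int_{\Sigma\setminus B_r(x)}\frac{(x\cdot\nu)^2}{(1-f)^2}+\int_{\Sigma\cap B_r(x)}\frac{(x\cdot\nu)^2}{(1+f)^2}.
\end{equation}
In particular, when $|\Sigma|\le8\pi$,
\begin{equation}\label{Deficit}
(8\pi-|\Sigma|)+\int_\Sigma(x\cdot\nu)^2+\int_{\Sigma\setminus B_r(x)}\frac{(x\cdot\nu)^2}{\dist(x,\cdot)^4}\lesssim\delta(x,r).
\end{equation}

A \emph{blowup} is a varifold limit in $\R^3$ of dilations of the $\Sigma_k$ at scales tending to zero. Bi's theorem \cite[Theorem 1.1]{Bi} states that a connected, properly embedded minimal surface in $\R^3$ without boundary and with density two at infinity is a catenoid or a singly periodic Scherk surface. We call the latter a \emph{tower}.

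\begin{lemma}\label{Blowups}
Every nonzero blowup is a plane, a sum of two planes, a catenoid or a tower. The convergence is smooth unless the limit consists of two planes that meet. If the genus of $\Sigma_k$ tends to infinity, then $\Sigma_k$ converges to a cross or to a great sphere with multiplicity two.
\end{lemma}

\begin{proof}
By \eqref{LiYau}, a blowup has area ratios at most two. By \cite{Wh}, it and its tangent cones are cycles mod $2$. The link of such a cone is thus a geodesic net \cite{AA} of even valence, counting multiplicity. If the valence is everywhere two, the cone is a plane. Otherwise it has a ray of density two and splits along that ray. It is then a sum of two planes, since four coplanar unit vectors with sum zero form two opposite pairs.

A blowup with a point of density two is a cone, hence a sum of two planes. Any other blowup is smooth, embedded and of multiplicity one, with density one or two at infinity. It consists of planes, or Bi's theorem applies.

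If the genus tends to infinity, the limit in $S^3$ has a point of density two, for otherwise the convergence would be smooth. The cone over the limit splits at that point, and so is a sum of two hyperplanes.
\end{proof}

\subsection{Scherk towers}
Up to similarity, the towers are
\[
M_\theta=\{\cos^2\theta\cosh(x_1/\cos\theta)-\sin^2\theta\cosh(x_2/\sin\theta)=\cos x_3\}.
\]
The four wings of $M_\theta$ converge exponentially to the half-planes
\[
|x_2|\cos\theta-|x_1|\sin\theta=b(\theta):=\sin2\theta\,\log\cot\theta .
\]
The \emph{torque} of a wing, meaning the flux through one period of it of the rotation field about the $x_3$-axis, is therefore $\pm2\pi b(\theta)$. Note that $b$ vanishes only at $\pi/4$, and that $b'(\pi/4)\ne0$.

The flux of $e_3$ through the part of a level set of $x_3$ within distance $R$ of the axis is
\begin{equation}\label{Tension}
4R-\tau(M_\theta)+o(1)\quad\text{as }R\to\infty,\qquad \tau(M_\theta)=\frac1\pi\int_{M_\theta\cap\{0<x_3<2\pi\}}\nu_3^2>0.
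\end{equation}
Indeed, up to $o(1)$ this flux is independent of the level, so it is $(2\pi)^{-1}\int(1-\nu_3^2)$ over one period. The divergence theorem for $(x_1,x_2,0)$ gives $\int(1+\nu_3^2)=8\pi R+o(1)$ over the same region. We call $\tau$ the \emph{tension}. It scales like a length, and the corresponding quantity for two planes is zero.

\subsection{Estimating nearly horizontal surfaces}
Given a great sphere $S$ with normal $e$, write points as $\sqrt{1-z^2}\,\omega+ze$ with $\omega\in S$. We call the $z$ direction \emph{vertical}. On a piece of $\Sigma$, let $P=d\omega(\nabla z)$, and let $N(\omega)$ be the number of points above $\omega$. The area formula gives
\begin{equation}\label{AreaFormula}
\omega_\#\mu=N\,d\omega+\omega_\#\Big(\big(\tfrac12|\nabla z|^2-z^2+O(|\nabla z|^4+z^4)\big)\mu\Big).
\end{equation}
A vector field $Y$ on $S$ extends to a \emph{horizontal} field, whose flow preserves $z$. Its divergence along $\Sigma$ is $\Div Y-\langle\nabla_PY,P\rangle+O(|\nabla Y||\nabla z|^4)$. Setting
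\[
\err(D)=\int_D|N-2|+\int_{\omega^{-1}(D)}(|\nabla z|^4+z^4)\,d\mu,
\]
we get, for $Y$ supported in $D$,
\begin{equation}\label{Stress}
\Big|\int\big(\tfrac12|\nabla z|^2-z^2\big)\Div Y-\langle\nabla_PY,P\rangle\,d\mu\Big|\lesssim\sup|\nabla Y|\,\err(D).
\end{equation}

\begin{lemma}\label{Error}
Let $M\subset\Sigma$ be an open set which $\omega$ maps properly to a disk $D_{2r}(x)$, with $|M|=(2+o(1))|D_{2r}|$. Suppose that $|z|\lesssim t$ on $M$ and $\int_M|\nabla z|^2\lesssim t^2r^2$, where $t\to0$. Then $\err(D_r)=o(t^2r^2)$. If in addition $|z|\lesssim tr$, then $\delta(x,r)\lesssim t^2$.
\end{lemma}

\begin{proof}
Fix a small $\kappa>0$. For $a\in D_r$ let $E(a,\varrho)$ be the integral of $|\nabla z|^2$ above $D_\varrho(a)$. Let $\varrho(a)$ be the largest $\varrho\in[0,r]$ with $E(a,\varrho)\ge\kappa^2\varrho^2$. Then $\varrho(a)=o(r)$.

The first variation formula for horizontal fields reads $\nabla N=\Div F$ with $\|F\|_{L^1}\lesssim\int(|\nabla z|^2+z^2)$. So on a disk with bounded area ratio and $E\le\kappa^2\varrho^2$, strong constancy shows that $N$ is close in $L^1_{loc}$ to an integer. Halving the radius repeatedly, we find that the area above $D_\varrho(a)$ is close to $2|D_\varrho|$ whenever $\varrho(a)<\varrho\le r/2$. Above almost every $a$ with $\varrho(a)=0$ we thus have $N=2$ and $|\nabla z|\le\kappa$.

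We claim that there are $L_0$ and an absolute constant $C$ so that, for large $k$ and every $a$ with $\varrho=\varrho(a)>0$,
\begin{equation}\label{Gain}
\err(D_{5L\varrho}(a))\le C\kappa^2E(a,L\varrho)\quad\text{for some }L\in[1,L_0].
\end{equation}
Otherwise we blow up a sequence of counterexamples at scale $\varrho$. By Lemma \ref{Blowups} the limit is a catenoid, a tower or two planes, where the planes may drift infinitely far apart vertically. The largest slope $\sigma$ of its planes at infinity is $O(\kappa)$, and the limit does not consist of horizontal planes. For planes we have $N\to2$ in $L^1_{loc}$, again by strong constancy. For planes and towers, $\sigma>0$, the left side of \eqref{Gain} is at most $C\sigma^4L^2+O(L)$ in the limit, and $E$ is at least a fixed multiple of $\sigma^2L^2$ for large $L$. For a catenoid the same holds with $O(1)$ in place of $O(L)$, and $E\to\infty$ with $L$ even if $\sigma=0$. In each case \eqref{Gain} holds for a fixed large $L$, which proves the claim.

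Vitali's covering lemma now gives $\err(D_r)\lesssim\kappa^2t^2r^2$, and $\kappa$ is arbitrary. The last statement follows from \eqref{AreaFormula}, since the points above $D_{r(1-Ct^2)}$ lie in $B_r(x)$.
\end{proof}

\section{Outline}

By Lemma \ref{Blowups} we must study surfaces near a cross and surfaces near a double sphere. For the latter we stretch the vertical direction.

\begin{definition}
We say that $\Sigma$ is \emph{thin} about $x$ at scale $r$ with slope $t$ if the following hold. We have $t\to0$, $\Theta(x,r)\to2$, and either $r\to0$ or $r=1$. Moreover, there are great spheres $S$ through $x$ and a constant $C$ so that, for each $L\ge1$ and large $k$, we have $|z|\le CL^{5/4}tr$ on $\Sigma\cap B_{Lr}(x)$.
\end{definition}

We then divide distances in $S$ by $r$, heights by $tr$, and $\mu$ by $r^2$. The rescaled spheres $S$ converge to the plane or to the unit sphere.

\begin{proposition}\label{Profile}
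Let $\Sigma$ be thin. After moving $S$ by $O(tr)$ in $B_r(x)$, the rescaled measures converge to the area measure of the base lifted to the graphs of $u$ and $-u$. Here $u\ge0$ is a Lipschitz function, which we call the \emph{profile}. If $r\to0$, then:
\begin{enumerate}
\item $u=|\ell|+c$, where $\ell$ is affine and $c\ge0$ is constant.
\item The rescaled measures $t^{-2}\omega_\#(P\otimes P\,\mu)$ converge to a measure with trace $\Delta(u^2)$ and with the same trace-free part as $2\nabla u\otimes\nabla u$.
\end{enumerate}
\end{proposition}

One should think of $|\ell|+c$ as a tower of infinitesimal angle, with scale $c$. The next proposition describes the surface where its two sheets are apart.

\begin{proposition}\label{Necks}
Let $\Sigma$ be thin, with $|\Sigma|\le8\pi$. Let $x'\in\Sigma$ be points whose rescaled projections converge to a point $\omega_\infty$ with $u(\omega_\infty)>0$.
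\begin{enumerate}
\item There are scales $a$ with $t^{11/10}r\le a\lesssim tr$ at which the blowup about $x'$ is a catenoid with vertical axis or a pair of disjoint horizontal planes.
\item If $u$ is a Jacobi field near $\omega_\infty$ and $\nabla u(\omega_\infty)\ne0$, the catenoid does not occur. Near $\omega_\infty$ the rescaled surfaces then consist of two graphs converging smoothly to $\pm u$.
\end{enumerate}
\end{proposition}

The conservation of scale is proved at once in a transverse and a degenerate case:
\begin{enumerate}
\item[(T)] $\Sigma$ converges to a cross with axis $\gamma$ and half-angle $\theta$.
\item[(D)] $|\Sigma|\le8\pi$, and $\Sigma$ is thin at scale $1$ with slope $\theta\to0$ and profile $|\ell|$, where $\ell$ is a linear function of norm one with zero set $\gamma$.
\end{enumerate}

\begin{proposition}\label{Scale}
In either case there are numbers $\lambda\to0$, curves $\Gamma\to\gamma$ and a constant $\Lambda$, equal to zero in case \emph{(T)}, so that the following hold with
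\[
\varphi(r)=\lambda^{3/4}r^{1/4}+\Lambda\lambda^{1/2}r^{3/2},\qquad \rho=\lambda+\dist(\cdot,\Gamma).
\]
\begin{enumerate}
\item For $x\in\Gamma$ and $r\ge\lambda$, the set $\Sigma\cap B_r(x)$ lies within $C\theta\varphi(r)$ of a cross. Where $\rho\ge C\lambda$, the surface consists of four graphs, called \emph{wings}, with $|\nabla^jA|\lesssim\theta\varphi(\rho)/\rho^{2+j}$. In case \emph{(D)} these statements refer to $\Sigma\cap U_{1/50}(\gamma)$.
\item In case \emph{(T)}, all blowups at scale $\lambda$ about points of $\Gamma$ are congruent to one and the same dilate of $M_\theta$.
\item In case \emph{(D)}, $\Sigma$ is thin about any points of $\Gamma$ at scale $\lambda$ with slope $\theta$, and the profile is positive. Moreover $8\pi-|\Sigma|\lesssim\theta^2\lambda$, and $\int_{\{\rho\le L\lambda\}}|\nabla z|^2\lesssim\theta^2\lambda$ for each fixed $L$.
\end{enumerate}
\end{proposition}

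In case (D) these propositions bound the genus well enough to exclude $\Sigma$ from Theorem \ref{Main}. In case (T) we must pass from approximate to exact symmetry, and for this we need the linear theory of the tower.

\begin{proposition}\label{Jacobi}
The Jacobi fields $v$ on $M_\theta$ with $|v|\le C(1+|x|)$ are spanned by the three translation fields $\nu_i$, the three rotation fields, the dilation field $x\cdot\nu$, and the field $v_\theta$ obtained by varying $\theta$.
\end{proposition}

\begin{proposition}\label{Symmetry}
In case \emph{(T)}, for large $k$, $\Sigma$ is invariant under the reflections in two orthogonal great spheres, and under a rotation along their circle of intersection. In each blowup of Proposition \ref{Scale}, these converge to the two reflections of the tower fixing its axis and to the translation by one period.
\end{proposition}

Once Proposition \ref{Symmetry} is known, the torque determines the angle, and a last comparison shows that $\Sigma$ is a Lawson surface.

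\section{Proof of Proposition \ref{Profile} and Proposition \ref{Necks}}

\subsection{The profile}

\begin{proof}[Proof of Proposition \ref{Profile}]
Work on the rescaled sphere. Put $Z=z/(tr)$ and $\hat P=P/t$, and write $[f]$ for the density of $\omega_\#(f\mu)$. By Caccioppoli's inequality and Lemma \ref{Error}, $[|\nabla z|^2/t^2]$ is bounded in $L^1_{loc}$, while $N$ and $[1]$ tend to $2$ in $L^1_{loc}$. The first variation formula for the fields $f(Z)Y$, and the equation $\Delta z=-2z$, give
\begin{align*}
\nabla[f(Z)]&=[f'(Z)\hat P]+\Div o(1)+o(1),\\
\Div[f'(Z)\hat P]&=[f''(Z)|\nabla z|^2/t^2]-2r^2[Zf'(Z)],
\end{align*}
where $o(1)$ tends to zero in $L^1_{loc}$.

By strong constancy, $[Z]$ and $[Z^2]$ converge in $L^1_{loc}$. So the heights of the two sheets converge in measure to functions $u_-\le u_+$. Taking $f=Z$ shows that $u_++u_-$ is a Jacobi field. By the growth bound it is affine on the plane, or linear on the sphere. After moving $S$ we have $u_\pm=\pm u$.

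Taking $f=Z^2/2$ gives the trace in (2). Approximating $f=|Z|$ shows that the measures $\Div[\sgn(Z)\hat P]$ are locally bounded, and that $u$ is subharmonic if $r\to0$. Taking for $f'$ the truncation of $Z$ at $\pm\eta$ shows that the integral of $|\nabla z|^2/t^2$ over $\{|Z|<\eta\}$ is locally $O(\eta)$.

We next show that the slopes of the sheets converge in measure. Let $\varsigma=\pm1$ be the sign of the Jacobian of $\omega$. Since $\Sigma$ is embedded, $\varsigma$ alternates along vertical lines, and we may take it positive at the top. Let $g_1$ and $g_2$ be the sums of $\varsigma Z$ and of $\varsigma|Z|$ over the fibers of $\omega$. By Stokes' theorem their gradients are obtained by differentiating under the sum. Hence
\[
\nabla g_1=[\sgn(Z)\hat P]+o(1),\qquad\nabla g_2=[\hat P]+o(1).
\]
Indeed, above most of $\{u>0\}$ there are two nearly horizontal sheets with $\varsigma=\sgn Z$. Above most of $\{u=0\}$ we have $|Z|<\eta$. The rest has area $o(1)$ and is handled by the Cauchy--Schwarz inequality.

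Thus each $\Delta g_i$ is a locally bounded measure plus $\Div o(1)$. The potential of the first term is precompact in $W^{1,1}_{loc}$. That of the second tends to zero in $L^1_{loc}$, and its gradient tends to zero in weak $L^1$. It follows that $\nabla g_1\to2\nabla u$ and $\nabla g_2\to0$ in measure. So the rescaled slopes converge in measure to $\pm\nabla u$.

Let $Q$ be the $(2,0)$ part of $[\hat P\otimes\hat P]$. By \eqref{Stress} and Lemma \ref{Error}, $\bar\partial Q$ is a multiple of $r^2\partial[Z^2]$ plus derivatives of terms $o(1)$. By the weak $L^1$ estimate again, $Q$ converges in measure to its distributional limit, which is therefore $2(\partial u)^2$. This completes (2).

If $r=1$, the equation for $(\partial u)^2$ puts it in every $L^p$. Then $u$ is H\"older continuous, and the equation shows that $(\partial u)^2$ is bounded. If $r\to0$, then $(\partial u)^2$ is entire, and its modulus has mean $O(L^{1/2})$ on $D_L$. So it is constant. Then $u$ is a function of one variable with $|u'|$ constant. As $u$ is convex and nonnegative, (1) follows.
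\end{proof}

\subsection{The size of the necks}

\begin{proof}[Proof of Proposition \ref{Necks} (1)]
Write $x$ for $x'$, and set
\[
h(\varrho)^2=\min_{|e|=1}\varrho^{-2}\int_{\Sigma\cap B_\varrho(x)}(e\cdot y)^2\,d\mu(y).
\]
If $h(\varrho)/\varrho$ is small, then $\Theta(x,\cdot)$ is close to a single integer on $[\varrho/100,\varrho/2]$. Since $\Theta(x,\varrho)\to1$ as $\varrho\to0$, for small $\kappa$ there is a largest $a\le r$ with $h(a)=\kappa a$. By continuity the integer is $2$ for $a\le\varrho\le r$. Also $a\lesssim tr$.

We first show that $\Sigma$ is thin at any scales $\varrho\to0$ at which this integer is $2$ and $t':=h(\varrho)/\varrho\to0$. Choose $S$ through $x$ with $|z|\lesssim t'\varrho$ on $\Sigma\cap B_{\varrho/2}(x)$. Lemma \ref{Error} gives $\delta(x,\varrho/8)\lesssim t'^2$. Let $d=\dist(x,\cdot)$. The function $z/\sin d$ is constant along geodesics from $x$. Consequently, for $d\le1$, the field $z^2\sin^{-3}(d)\nabla d$ has divergence $O(|z||x\cdot\nu|/d^4)$ along $\Sigma$. Let $J(R)$ be its flux through $\partial B_R(x)$. By \eqref{Deficit} and the coarea formula,
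\[
J(R)\lesssim t'^2+t'\Big(t'^2+\int_{\varrho/8}^RJ(R')\frac{dR'}{R'}\Big)^{1/2}.
\]
Hence $J(L\varrho)\lesssim t'^2\log(2L)$. The mean value inequality shows that $\Sigma$ is thin at scale $\varrho$ with slope $t'$.

Put $\eta=1/20$. For a profile $u=|\ell|+c$, the limit of $h(\varrho)^2$ is $2\varrho^{-2}\int_{D_\varrho}u^2$. If $h(1)=1$ and $h(2)\ge2^\eta$, then $|\nabla\ell|$ is bounded below, and $h(2\varrho)/h(\varrho)\to2$ uniformly as $\varrho\to\infty$. By Proposition \ref{Profile} and compactness we can therefore fix $L\ge2$ and $\kappa$ so that, for $a\le\varrho\le\kappa r$,
\[
h(2\varrho)\ge2^\eta h(\varrho)\quad\Longrightarrow\quad h(2\varrho')\ge2^\eta h(\varrho')\ \text{ for all }\varrho'\in[L\varrho,L^2\varrho].
\]
The profile in the statement is continuous and positive at $\omega_\infty$, so $h(2cr)<2^\eta h(cr)$ for a small fixed $c$. Iterating the implication shows that $h(2\varrho)<2^\eta h(\varrho)$ for $a\le\varrho\le cr/L$. Thus
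\begin{equation}\label{Slow}
h(\varrho)\lesssim a(\varrho/a)^\eta\qquad(a\le\varrho\le cr/L).
\end{equation}
At the upper end $h\gtrsim tr$, so $a\gtrsim t^{20/19}r$.

The blowup at scale $a$ has density two at infinity, does not lie in a plane, and has sublinear height. By Lemma \ref{Blowups} it is a catenoid or two parallel planes. The optimal spheres at scales $\varrho$ and $2\varrho$ differ by $O(h(2\varrho)/\varrho)$. Summing with \eqref{Slow} shows that the plane at infinity of the blowup is horizontal.
\end{proof}

\subsection{Balancing the necks}
We use the gradient estimate of Duzaar and Mingione \cite{DM} in the following form. Suppose that $\Div\mathbf a(\omega,\nabla w)=\sigma$ in a disk $D_{2R}$. Assume that $\mathbf a$ is uniformly elliptic, that $\mathbf a(\omega,0)=0$, and that $|\mathbf a(\omega,\xi)-\mathbf a(\omega',\xi)|\lesssim|\omega-\omega'||\xi|$. Then on $D_R$,
\begin{equation}\label{Potential}
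|\nabla w(\omega)|\lesssim R^{-2}\int_{D_{2R}}|\nabla w|+\int_{D_{2R}}\frac{d|\sigma|(\omega')}{|\omega-\omega'|}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{Necks} (2)]
Suppose that the catenoid occurs, with waist radius $a_0\gtrsim t^{11/10}r$. We work in a disk $D_{cr}$ centered below it, with $c$ so small that $\nabla u$ is nearly constant there.

By (1), the curves on which $\nu$ is horizontal are the waists of catenoidal necks, of radii $a_j\lesssim tr$. By \eqref{Slow}, no other part of the surface lies above or below a neck. So the disks $D^j$ of radii $10a_j$ centered below the necks are disjoint, and outside them $\Sigma$ consists of two graphs $u_-<u_+$ of bounded slope. Extend $u_\pm$ over $D^j$ with $|\nabla u_\pm|+a_j|\nabla^2u_\pm|\lesssim1$. The area element of a graph is $((1-u_\pm^2)^2+|\nabla u_\pm|^2)^{1/2}$, and the minimal surface equation becomes
\[
(\Delta+2)u_\pm=\pm\sigma_\pm+\Div f+f_0,\qquad|f|+|f_0|\lesssim(|\nabla u_\pm|+|u_\pm|)^3.
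\]
Here $\sigma_\pm$ is supported on the $D^j$, where $|\sigma_\pm|\lesssim1/a_j$ and $\int_{D^j}\sigma_\pm=(2\pi+o(1))a_j$.

Let $\varrho_n=8^{-n-1}cr$. Let $b_n$ be the sum of the $a_j$ for which $D^j$ meets $D_{\varrho_n}$, and put $F_n=b_n/(t\varrho_n)$. Since the profile is a Jacobi field, testing the equation with a cutoff function gives $F_0\to0$. We claim that
\begin{equation}\label{Iteration}
F_{n+1}\lesssim F_n^2+t^2
\end{equation}
as long as $\varrho_n\ge t^{1/2}r$ and $F_0+\dots+F_n$ is below a small constant. Given this, the sum remains $o(1)$, and $F_n\lesssim t^2$ by the time $\varrho_n$ reaches $t^{1/2}r$. Then $a_0\le b_n\lesssim t^3r$, a contradiction.

We prove \eqref{Iteration}. For $i\le n$, estimate \eqref{Potential} gives $|\nabla u_\pm|\lesssim\min(1,t+I_i)$ on $D_{\varrho_i/2}$. Here $I_i$ is the contribution of the disks meeting $D_{\varrho_i}$, and $\|I_i\|_{L^{2,\infty}}\lesssim b_i$. Write $b=b_n$ and $\varrho=\varrho_n$. Integrating distribution functions, we get
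\begin{gather*}
\big\||f|+|f_0|\big\|_{L^1(D_{\varrho_i/2})}\lesssim b_i^2+t^3\varrho_i^2,\qquad
\big\||f|+|f_0|\big\|_{L^{2,1}(D_{\varrho/2})}\lesssim b+t^3\varrho,\\
\err(D_{\varrho/2})\lesssim b^2+t^4\varrho^2 .
\end{gather*}

Using a radial fundamental solution of $\Delta+2$, write $u_\pm=v+p+q$ on $D_{\varrho/2}$. Here $p$ is the potential of $\pm\sigma_\pm$ and $q$ is that of $\Div f+f_0$, with $\sigma_\pm$, $f$ and $f_0$ restricted to this disk. Then $v$ is a Jacobi field, and
\[
\|\nabla p\|_{L^{2,\infty}}\lesssim b,\qquad\|\nabla q\|_{L^{2,1}}\lesssim b+t^3\varrho .
\]
The same bounds hold for $p$ and $q$ themselves. For $n=0$ the rescaled $v$ converges to $\pm u$. For general $n$, the sources in the intermediate annuli change $\nabla v$ on $D_{\varrho/4}$ by at most $C\sum_{i\le n}(tF_i+t^3)$. So $\nabla v/t$ is close to $\pm\nabla u$ there, and $|\nabla^2v|\lesssim t/\varrho$ on $D_{\varrho/5}$.

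Let $Y$ be a nearly constant unit field in the direction of $\nabla u$, multiplied by a cutoff function equal to $1$ on $D_{\varrho/6}$ and supported in $D_{\varrho/5}$. Consider the quadratic form
\[
B(w)=\int\big(\tfrac12|\nabla w|^2-w^2\big)\Div Y-\langle\nabla_{\nabla w}Y,\nabla w\rangle=\int(Y\cdot\nabla w)(\Delta+2)w,
\]
and put $\mathcal E=b^2/\varrho+t^4\varrho$. By \eqref{Stress}, $|B(u_+)+B(u_-)|\lesssim\mathcal E$.

Now expand $B(v+p+q)$. The terms in $(p,q)$ and $(q,q)$ are $O(\mathcal E)$ by the first expression for $B$. The term in $(v,q)$ is $O(\mathcal E)$ by the second. So is $B(p)=\pm\int(Y\cdot\nabla p)\sigma_\pm$, because after symmetrizing in the two variables its kernel is bounded by $C\sup|\nabla Y|$. Finally $B(v)=0$. What remains is
\[
\pm\int(Y\cdot\nabla v)\sigma_\pm\ge C^{-1}t\,b_{n+1}-C\mathcal E
\]
for both signs. Hence $tb_{n+1}\lesssim\mathcal E$, which is \eqref{Iteration}.

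Without necks the surface consists of two graphs of small slope, and the smooth convergence follows from elliptic estimates.
\end{proof}

\section{Proof of Proposition \ref{Scale}}

\subsection{The definition of the scale}
In case (T), let $X$ be the limit cross, put $r_0=\pi$ and $\Lambda=0$, and call every $x\in\Sigma$ admissible.

In case (D), put $r_0=1/10$, let $\Lambda\ge1$ be a constant to be chosen, and call the points of $\Sigma\cap U_{1/100}(\gamma)$ admissible. Let $X$ be the cross with axis $\gamma$ and half-angle $\theta$ that is bisected by $S$. Then $\Sigma\cap U_{1/2}(\gamma)$ lies within $o(\theta)$ of $X$. This follows from Proposition \ref{Necks} (2) away from $\gamma$, and from the mean value inequality near $\gamma$.

In both cases $S$ denotes a sphere through $\gamma$ making the angle $\theta$ with both spheres of $X$. We use longitude and latitude $(s,y)$ on $S$, with $\gamma=\{y=0\}$.

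Let $\beta(x,r)$ be the least number such that $\Sigma\cap B_r(x)$ lies within $\theta\beta(x,r)$ of a cross whose normals are within $\theta/10$ of those of $X$. We define $\lambda$ as the infimum of the numbers for which
\begin{equation}\label{Beta}
\beta(x,r)\le\varphi(r)\quad\text{for all admissible $x$ and all }r\in[\lambda,r_0].
\end{equation}
Then $\lambda\to0$, and $\lambda>0$ because $\Sigma$ is not totally geodesic. Since \eqref{Beta} fails for $\lambda/2$, there are an admissible $x_*$ and $r_*\in[\lambda/2,r_0]$ with
\begin{equation}\label{Extremal}
\beta(x_*,r_*)\ge\varphi(r_*)/2.
\end{equation}

\begin{lemma}\label{Sheets}
For each large constant $L$ there are smooth surfaces $W_1,W_2$, crossing along a closed curve $\Gamma$ which is a graph of small slope over $\gamma$, with the following properties. Here $\rho_L=L\lambda+\dist(\cdot,\Gamma)$, and in case \emph{(D)} we work in $U_{1/50}(\gamma)$.
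\begin{enumerate}
\item $\Sigma=W_1\cup W_2$ where $\rho_L\ge CL\lambda$. Elsewhere $\Sigma$ is within $C\theta\varphi(L\lambda)$ of $W_1\cup W_2$.
\item On $W_i$ we have $|\nabla^jA|\lesssim\theta\varphi(\rho_L)/\rho_L^{2+j}$.
\item For $x\in\Gamma$ and $L\lambda\le r\le r_0$, the set $W_i\cap B_r(x)$ is the graph of a function $v_i$ over a great sphere $S_i(x,r)$, with
\[
|v_i|\lesssim\theta\varphi(r),\qquad|\nabla v_i|\lesssim\theta\big(\varphi(\rho_L)/\rho_L+\varphi(r)/r\big).
\]
\end{enumerate}
The constants do not depend on $L$ or $\Lambda$.
\end{lemma}

\begin{proof}
The sum of $\varphi(r)/r$ over dyadic $r\in[L\lambda,r_0]$ is $O(L^{-3/4})+o(1)$. We descend through these scales, starting from $r_0$.

Suppose that a ball of radius $r$ is centered within $r/10$ of the axis of its cross from \eqref{Beta}. Suppose also that, outside the $r/100$-tube about this axis and away from the boundary of the ball, $\Sigma$ consists of four graphs. Consider a ball of radius $r/2$ in its middle, centered at a point of $\Sigma$ within $r/50$ of the axis. It contains pieces of all four graphs. So on this ball the spheres of the two crosses agree to within $C\theta\varphi(r)$, and their axes to within $C\varphi(r)$. Outside the new tube, $\Sigma$ lies in four disjoint thin slabs. It has multiplicity one in each, because they overlap the old graphs. By Allard's theorem and elliptic estimates it again consists of four graphs, with the bounds in (2).

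At scale $L\lambda$ we join opposite wings to the corresponding spheres by a partition of unity. This gives $W_1$ and $W_2$. Summing the changes of the spheres from scale to scale gives (3).
\end{proof}

This proves Proposition \ref{Scale} (1). We keep $L$ fixed until Section \ref{Conservation}, and we write $W=W_1\cup W_2$. Let $x\in\Gamma$ and $r\ge L\lambda$. Above $D_{2r}(\omega(x))$, the surfaces $\Sigma$ and $W$ differ only over a strip $\mathcal S$ of width $O(\lambda)$. For both surfaces,
\begin{equation}\label{Strip}
\int_{\mathcal S}|N-2|+\int_{\omega^{-1}(\mathcal S)}(|\nabla z|^2+z^2)\lesssim\theta^2\lambda r.
\end{equation}
In case (T) this is an area bound. In case (D), $z$ oscillates by $O(\theta\lambda)$ above disks of radius $O(\lambda)$ centered in $\mathcal S$, and we apply Caccioppoli's inequality and Lemma \ref{Error} on them.

In case (D), estimate \eqref{Strip} also holds relative to a sphere through $x$ within $O(\theta)$ of $S$. By \eqref{AreaFormula}, the ratio $\Theta(x,r)$ of $\Sigma$ is then at least that of $W$ minus $C\theta^2\lambda/r$. By Lemma \ref{Sheets} (3), the ratio of $W_i$ is at least $1-C\theta^2\varphi(r)^2/r^2$. Hence, for $r\le1/100$,
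\begin{equation}\label{SmallDelta}
\delta(x,r)\lesssim\theta^2\lambda\,(r^{-1}+\Lambda^2r).
\end{equation}
Once $\Lambda$ is fixed, \eqref{Deficit}, \eqref{Strip} and \eqref{SmallDelta} give the two estimates in Proposition \ref{Scale} (3).

\subsection{The scale is attained}

\begin{lemma}\label{Attained}
We have $r_*+\dist(x_*,\Gamma)\lesssim\lambda$, provided in case \emph{(D)} that $\Lambda$ is suitably chosen.
\end{lemma}

\begin{proof}
If $\dist(x_*,\Gamma)/r_*\to\infty$, then Lemma \ref{Sheets} (2) contradicts \eqref{Extremal}. So it suffices to exclude $r_*/\lambda\to\infty$. If in case (D) this happened for every $\Lambda$, it would also happen for a sequence $\Lambda\to\infty$ with $\Lambda^2\lambda\to0$, and we use such a sequence. Write $r=r_*$, and note that $\lambda=o(\varphi(r))$.

Suppose first that $r\to0$ or that we are in case (T). Let $x\in\Gamma$ be nearest to $x_*$, and write $W_i$ as the graph of $v_i$ over $S_i(x,r)$. By Lemma \ref{Sheets}, after rescaling by $r$ the functions $v_i/(\theta\varphi(r))$ converge locally uniformly. The limits grow at most like the power $3/2$ of the distance.

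Let $V$ be a compactly supported vector field, bounded in $C^3$ at scale $r$. Since $\int|\nabla v_i|^2\lesssim\theta^2(\lambda r+\varphi(r)^2)$ on its support, the first variation of $W$ in the direction $V$ is
\[
\sum_i\int_{S_i(x,r)}\big(\nabla v_i\cdot\nabla V^\perp-2v_iV^\perp\big)+o(\theta^2\varphi(r)).
\]
The first variation of $\Sigma$ is zero. By \eqref{Strip} the two differ by $O(\theta\lambda)$ if $V$ is $\zeta(\omega)$ times the gradient of $z$ in $S^3$, and by $O(\theta^2\lambda)$ if $V=\zeta(\omega)\partial_y$. Near $\gamma$, the first field has asymptotically equal normal components on the two spheres, comparable to $\zeta$. The second has asymptotically opposite ones, comparable to $\theta\zeta$. So the sum and the difference of the two limits are Jacobi fields, across the axis as well as away from it. They are therefore affine on the plane, or linear on the sphere. Then $\beta(x_*,r)=o(\varphi(r))$, contradicting \eqref{Extremal}.

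It remains to treat case (D) with $r$ bounded below. Since $\Lambda\to\infty$, estimates \eqref{Deficit} and \eqref{SmallDelta} at small fixed radii give $\int_\Sigma(x\cdot\nu)^2=o(\theta^2\varphi(1)^2)$ for every $x\in\Gamma$. Take two such points at distance $\pi/2$, and let $\vartheta$ be the angle about the great circle through them. For fixed $d>0$, each wing in $U_{1/2}(\gamma)\setminus U_{d/2}(\gamma)$ is a graph of $\vartheta$ over a domain in a half-sphere. The two integrals bound its Dirichlet energy. By elliptic estimates, the wing lies within $o(\theta\varphi(1))$ of a half-sphere $\{\vartheta=\text{const}\}$ in $U_{1/4}(\gamma)\setminus U_d(\gamma)$.

We compare with the crosses at scale $10d$. Opposite half-spheres then form a great sphere up to an angle $O(\theta\varphi(d)/d)$. It follows that $\beta(x_*,r)\lesssim(d^{1/2}+o(1))\varphi(1)$. For small $d$ this contradicts \eqref{Extremal}.
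\end{proof}

We now fix $\Lambda$, and consider limits at scale $\lambda$ about points of $\Gamma$.

In case (T), by Lemmas \ref{Blowups} and \ref{Sheets}, the limit is a pair of planes or a dilate of $M_\theta$. Near $x_*$ it is a tower, by \eqref{Extremal}.

In case (D), $\Sigma$ is thin with slope $\theta$. By Proposition \ref{Profile} and Lemma \ref{Sheets}, the profile is $|y-y_0|+c$, and the sphere of Proposition \ref{Profile} is within $o(\theta)$ of $S$. If $c=0$, then Proposition \ref{Necks} (2) and the mean value inequality give $\beta=o(\lambda)$ on balls of radius $O(\lambda)$. So $c>0$ near $x_*$. We call $4c$ the tension of this profile.

To finish the proof of Proposition \ref{Scale}, it suffices to show that all these limits have the same tension.

\subsection{Conservation of the tension}\label{Conservation}
By Lemma \ref{Sheets} (3) we may replace $X$ by a cross within $C\theta\varphi(1)$ of $W$, and we let $\gamma$, $S$ and $(s,y)$ refer to it. Near $\gamma$, the surface $W_i$ is a graph $z=u_i(s,y)$, and the spheres of $X$ are graphs $z=\ell_i(y)$. The differences $w_i=u_i-\ell_i$ satisfy
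\[
|w_i|+|\nabla w_i|\lesssim\theta\big((\lambda/\rho_L)^{3/4}+\Lambda\lambda^{1/2}\big).
\]

Let $K=\partial_s$ be the rotation field along $\gamma$, and put $\hat K=K/|K|$. The area of a graph is $\int\mathcal L\,ds\,dy$, where
\[
\mathcal L=\cos y\,\big((1-u^2)^2+u_y^2+u_s^2/\cos^2y\big)^{1/2}.
\]
Its first variation in the direction $\zeta K$ is $\int(F\zeta_s+J\zeta_y)\,ds\,dy$, with $F=\mathcal L-u_s\mathcal L_{u_s}$ and $J=-u_s\mathcal L_{u_y}$. Geometrically, $F\,ds\,dy=(1-(\hat K\cdot\nu)^2)\,d\mu$. Let $\mathcal L_i(y)$ and $p_i(y)$ be the values of $\mathcal L$ and $\mathcal L_{u_y}$ on $\ell_i$. Since $\ell_i$ solves the Euler--Lagrange equation, on $W_i$ we have
\[
F=\mathcal L_i+\partial_y(p_iw_i)+\tilde F_i,\qquad J=-\partial_s(p_iw_i)+\tilde J_i,
\]
where $\tilde F_i$ and $\tilde J_i$ vanish to second order in $(w_i,\nabla w_i)$. Only these remainders contribute to the first variation.

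Let $\tau_L(s)\,ds$ be the image under $s$ of the measure $(1-(\hat K\cdot\nu)^2)\mu$ of $W$, minus that of $\Sigma$. Take $\zeta=\chi(s)\psi(y)$, where $\psi$ cuts off between $|y|=R$ and $|y|=2R$. Since $\Sigma$ is stationary,
\[
\int\chi'\tau_L\,ds=\sum_i\int(\chi'\psi\tilde F_i+\chi\psi'\tilde J_i)\,ds\,dy .
\]
For each $s$ we have
\[
\int\psi|\tilde F_i|\,dy\lesssim\theta^2\lambda(L^{-1/2}+\Lambda^2R),\qquad
\Big|\int\psi'\tilde J_i\,dy\Big|\lesssim\theta^2\lambda(\Lambda^2R^{1/2}+o(1)).
\]
The second bound holds because $\int\psi'=0$ and, by Lemma \ref{Sheets} (3), $\nabla w_i$ varies by $O(\theta\varphi(R)/R)$ on the support of $\psi'$. We take for $\chi'$ the difference of two bumps of width $\lambda$ and integral one, and let $k\to\infty$ and then $R\to0$. The averages of $\tau_L/(\theta^2\lambda)$ against the two bumps then differ by $O(L^{-1/2})$.

We now compute these averages. In the limit at scale $\lambda$, each $W_i$ has slope $O((L+|y|)^{-3/4})$ relative to a fixed plane parallel to the axis. In case (T), its flux within a large distance $R'$ of the axis is therefore $2R'+O(L^{-1/2})$. By \eqref{Tension}, the average of $\tau_L/\lambda$ tends to the tension plus $O(L^{-1/2})$.

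In case (D), use \eqref{AreaFormula} and Lemma \ref{Error}. Up to $o(\theta^2)$ in mean, the flux density of either surface is $2$ plus half the difference of the $yy$ and $ss$ components of $\omega_\#(P\otimes P\mu)$. For $\Sigma$ this is $2+\theta^2$ in the weak limit, by Proposition \ref{Profile} (2). The rescaled $W_i$ tends to the graph of $\pm(y-y_0+w)$, where $w$ passes from $-c$ to $c$ over a width $O(L)$ with gradient $O(L^{-3/4})$. Each of the two sheets contributes
\[
\int\tfrac12\big((1+w_y)^2-w_s^2-1\big)\,dy=2c+O(L^{-1/2}).
\]
So the average of $\tau_L/(\theta^2\lambda)$ tends to $4c+O(L^{-1/2})$.

The tension does not depend on $L$, and letting $L\to\infty$ completes the proof. \qed

\section{Proof of Proposition \ref{Jacobi} and Proposition \ref{Symmetry}}

\subsection{Jacobi fields}

\begin{proof}[Proof of Proposition \ref{Jacobi}]
Let $T$ be the translation by $2\pi e_3$. The Gauss map takes $M_\theta/T$ conformally onto $S^2$ minus four points $p_j$ of the equator, and turns the Jacobi equation into $(\Delta+2)v=0$. Each slab $j\pi<x_3<(j+1)\pi$ corresponds to a hemisphere.

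Fix $\xi\in(0,2\pi)$. Consider the form $Q(f)=\int_{S^2}|\nabla f|^2-2|f|^2$ on functions of finite energy with $f\circ T=e^{i\xi}f$. We claim that its kernel is trivial.

The functions equal to a multiple of $\nu_3$ on each slab form a two-dimensional space on which $Q$ vanishes. A nonzero such function is not in the kernel, since it is $C^1$ only if all the multiples agree. So $Q$ has index at least two. If the kernel were nontrivial, there would be $f\ne0$ with $Q(f)\le0$ and with mean zero on both hemispheres. The first positive Neumann eigenvalue of a hemisphere is $2$, so $f=a_j\cdot\nu$ on the $j$th slab, with $a_j$ horizontal. Continuity forces all $a_j$ to agree, which is impossible for $e^{i\xi}\ne1$. This proves the claim.

The ends of $M_\theta/T$ are asymptotic to flat cylinders. So on these quasi-periodic functions zero is not in the essential spectrum of the Jacobi operator, and by the claim the operator is invertible. The inverse depends smoothly on $\xi$ and takes compactly supported functions to exponentially decaying ones. Now let $v$ be a Jacobi field of at most linear growth. Pairing it with such solutions shows that its Floquet transform $\sum_ne^{-in\xi}v(T^nx)$, a distribution in $\xi$, is supported at $\xi=0$. Thus $v(T^nx)$ is a polynomial in $n$, of degree at most one.

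Hence $v\circ T-v$ is periodic and bounded, and so equals $a\cdot\nu$ for some vector $a$. After subtracting a dilation field and rotation fields about horizontal axes, we may assume that $v$ is periodic. On $S^2$ it then has at most logarithmic singularities. So $(\Delta+2)v=\sum c_j\delta_{p_j}$, and necessarily $\sum c_jp_j=0$. The space of such $v$ has dimension at most five. It contains the three $\nu_i$, the rotation field about the axis, and $v_\theta$, which are independent.
\end{proof}

\subsection{The reflections}
For the rest of this section we are in case (T). We dilate $S^3$ to a sphere of radius $m\to\infty$, chosen so that the limits about points of $\Gamma$ are congruent to $M_\theta$. Put $\rho=1+\dist(\cdot,\Gamma)$. By Proposition \ref{Scale}, $|\nabla^jA|\lesssim\rho^{-7/4-j}$ on $\Sigma$, and $\Sigma$ lies within $Cr^{1/4}$ of a cross in each ball of radius $r\ge1$ centered on $\Gamma$.

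For $p\in\Gamma$ and an isometry $G$ we set
\[
\mathcal C_p=\{x\in\Sigma:|x-p|\le C_0\rho(x)\},\qquad\|G\|_p=\sup_{x\in\mathcal C_p}\rho(x)^{-1/3}\dist(Gx,\Sigma),
\]
where $C_0$ is a large constant. If $\|G\|_p$ is small, then well inside $\mathcal C_p$ the surface $G^{-1}\Sigma$ is the normal graph over $\Sigma$ of a function $v$ with $|\nabla^jv|\lesssim\|G\|_p\rho^{1/3-j}$.

Fix one of the two spheres bisecting the limit cross. Let $R_p$ minimize $\|R\|_p$ among the reflections whose mirrors pass within $C_0$ of $p$ and make at most a small fixed angle with this sphere. Put $\varepsilon=\sup_p\|R_p\|_p$. Since $1/4<1/3$, we have $\varepsilon\to0$, and $R_p$ converges to the corresponding reflection of the tower at $p$. We claim that $\varepsilon=0$ for large $k$. Suppose not.

A nonzero infinitesimal rotation which moves a bisecting mirror normally to itself is not tangent to either sheet of the cross. For $C(1+|p-q|)\le r\le m$, and also for $r=m$, the set $\mathcal C_p\cap\mathcal C_q$ contains nearly flat pieces of the wings of size comparable to $r$. Comparing $R_p$ and $R_q$ on these pieces gives
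\begin{equation}\label{Mirrors}
|R_px-R_qx|\lesssim\varepsilon(1+|p-q|+|x-p|)^{1/3}.
\end{equation}
Glue the maps $R_q$ by a partition of unity on $\Sigma$ at scale $\rho$, and project to the nearest point of $\Sigma$. This gives a local diffeomorphism $\sigma:\Sigma\to\Sigma$.

Choose $p$ with $\|R_p\|_p\ge\varepsilon/2$, and write $R_p\sigma(x)=x+w(x)$. By \eqref{Mirrors},
\[
|w|\lesssim\varepsilon(1+|x-p|)^{1/3},\qquad|\nabla w|\lesssim\varepsilon\rho^{-2/3}.
\]
We examine the normal component of $w/(\varepsilon r^{1/3})$ at each scale $r$ about $p$.

For $r=1$ it converges to a Jacobi field on the tower with sublinear growth. This field is odd under the reflection, because $R_p$ is an involution. By Proposition \ref{Jacobi} it is a translation normal to the mirror. We remove it by moving the mirror a distance $O(\varepsilon)$, which does not affect the limits at larger scales.

Let $r\to\infty$. The rescaled fields $w/(\varepsilon r^{1/3})$ are uniformly H\"older continuous and have uniformly integrable gradients. They converge to a continuous field of class $W^{1,1}_{loc}$ on a pair of planes or spheres, vanishing at $p$. Let $v_1,v_2$ be its normal components. Both $x$ and $x+w(x)$ are minimal immersions of $\Sigma$. We subtract their first variation formulas for a smooth field $V$, and pass to the limit. This gives
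\[
Q_1(v_1,V^\perp)+Q_2(v_2,V^\perp)=0,
\]
where $Q_i$ is the second variation form of the $i$th sheet. Taking $V$ tangent to one sheet shows that each $v_i$ is a Jacobi field across the axis.

If $r/m\to0$, then $v_i$ is harmonic with $|v_i|\lesssim|x|^{1/3}$, and so $v_i=0$. If $r=m$, then $v_1$ is a linear function vanishing at $p$, and it determines $v_2$ by oddness. These pairs form a two-dimensional space, so they all arise from tilting the mirror about $p$. We remove the limit by a tilt through an angle $O(\varepsilon m^{-2/3})$, which does not affect the smaller scales.

The resulting reflection $R$ has $\|R\|_p=o(\varepsilon)$, contradicting the choice of $R_p$. So $\varepsilon=0$. By \eqref{Mirrors} all the $R_p$ coincide, and by analyticity this reflection preserves $\Sigma$.

We obtain one reflection for each bisecting sphere. The square of their product is a rotation through a small angle about the intersection of the mirrors. It is trivial, since otherwise one of its powers would move the limit cross. So the mirrors are orthogonal.

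\subsection{The rotation}
We now let $\gamma$ be the intersection of the mirrors. It is the axis of every limit tower, and we may take $\Gamma=\gamma$. The wings are graphs of functions $u$ over the half-spheres of a cross with axis $\gamma$, with $|u|/\rho+|\nabla u|\lesssim\rho^{-3/4}$. Let $T_\alpha$ be the rotation along $\gamma$ through arclength $\alpha$, and let $K$ be its generator. Then $|K\cdot\nu|\lesssim\rho^{-3/4}$.

Let $\alpha_p$ minimize $\|T_\alpha\|_p$ for $|\alpha-2\pi|\le1$, and now put $\varepsilon=\sup_p\|T_{\alpha_p}\|_p$. Then $\varepsilon\to0$, and $\alpha_p\to2\pi$ uniformly. Suppose that $\varepsilon>0$. As $K$ is not tangent to the tower, $|\alpha_p-\alpha_q|\lesssim\varepsilon$ when $|p-q|\le1$. Hence $|\alpha_p-\alpha_q|\lesssim\varepsilon(1+|p-q|)$ in general.

Choose $p$ with $\|T_{\alpha_p}\|_p\ge\varepsilon/2$. The surface $\Sigma'=T_{\alpha_p}^{-1}\Sigma$ is the normal graph over $\Sigma$ of a function $v$ with
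\begin{equation}\label{Slip}
|v|\lesssim\varepsilon\big(\rho^{1/3}+|x-p|\rho^{-3/4}\big).
\end{equation}
At scales $r\to\infty$, the function $v/(\varepsilon r^{1/3})$ converges on each wing to a Jacobi field bounded by a multiple of the cube root of the distance to the axis. On a half-plane such a field is zero. On a hemisphere it is a multiple of the height function. But the wing meets the circle fixed by all $T_\alpha$ near its pole, and $v$ vanishes there. So this limit is zero as well.

At scale $1$, the function $v/\varepsilon$ converges to a Jacobi field on the tower which is even under both reflections. By \eqref{Slip} and Proposition \ref{Jacobi}, it is $c_1\nu_3+c_2\,x\cdot\nu$. We claim that $c_2=0$.

Let $\chi(s)$ be a bump at $p$ of width one and integral one. The flux
\[
\Phi(\Sigma)=\int_\Sigma\chi(s)\big(1-(\hat K\cdot\nu)^2\big)\,d\mu
\]
does not change when $\chi$ is translated, by the first variation formula for the fields $\zeta(s)K$. Thus $\Phi(\Sigma')=\Phi(\Sigma)$. Cut each wing of both surfaces at distance $L$ from $\gamma$, measured in its half-sphere. Beyond the cut the integrand is an even function of $(u,\nabla u)$. So the outer contributions differ by at most
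\[
C\int_L^\infty\rho^{-3/4}\,\varepsilon\rho^{-2/3}\,d\rho\lesssim\varepsilon L^{-5/12}.
\]
The difference of the inner contributions, divided by $\varepsilon$, converges to the derivative of the inner flux along the towers $(1+c_2t)M_\theta+c_1te_3$. By \eqref{Tension} and the exponential decay of the wings, this derivative tends to $-c_2\tau(M_\theta)$ as $L\to\infty$. Hence $c_2=0$.

Changing $\alpha_p$ by $O(\varepsilon)$ removes $c_1$, and gives a rotation with $\|T_\alpha\|_p=o(\varepsilon)$. This is a contradiction. So $\varepsilon=0$ for large $k$, and $T_{\alpha_p}$ preserves $\Sigma$. This completes the proof of Proposition \ref{Symmetry}. \qed

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{Cross}]
It suffices to prove the conclusion along a subsequence. The rotations along $\gamma$ preserving $\Sigma$ form a finite cyclic group, and by Proposition \ref{Symmetry} its generator converges to the period of the tower. Adjusting the dilation slightly, we may assume that the generator is $T_{2\pi}$, so that $m$ is an integer. The surface consists of four disks and $m$ periods of Euler characteristic $-2$. So it has genus $m-1$.

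Let $d$ be the distance to $\gamma$, and fix a large $d_0$. Each curve of $\Sigma\cap\{d=d_0\}$ bounds a wing, so the flux through it of the rotation field about $\gamma$ is zero. By periodicity the flux through one period is zero. In the limit $b(\theta)=0$, so $\theta=\pi/4$.

The surfaces $\Sigma'=\xi_{m-1,1}$ also converge to a cross (see \cite{HHT}), so all of the above applies to them, with the same $m$. Position $\Sigma'$ so that it has the same mirrors and the same limit tower as $\Sigma$. The tower meets its axis orthogonally at a point $o$. After a small rotation along $\gamma$, the two surfaces meet $\gamma$ at the same point near $o$.

Near $\gamma$, the surface $\Sigma'$ is the normal graph over $\Sigma$ of a periodic function $v$. Let $\varepsilon$ be the supremum of $|v|$ on $\{d\le2d_0\}$, and suppose that $\varepsilon>0$. Where $d\ge d_0$, the wings of both surfaces are graphs of the angle about $\gamma$ over a cap in a half-sphere. Rotations about $\gamma$ are isometries, so the difference of these angle functions obeys the maximum principle. Hence $|v|\lesssim\varepsilon(1+d)$.

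Therefore $v/\varepsilon$ converges to a nonzero periodic Jacobi field of at most linear growth, even under both reflections. By Proposition \ref{Jacobi} it is $c_1\nu_3+c_2v_\theta$. The wings of both surfaces have zero torque, so $c_2b'(\pi/4)=0$ and $c_2=0$. The field vanishes at $o$, so $c_1=0$. This contradiction shows that $\varepsilon=0$, and so $\Sigma=\Sigma'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Suppose that there are counterexamples $\Sigma$ with genus $g\to\infty$. They have area less than $8\pi$, so they are embedded \cite{LY}. By Lemma \ref{Blowups} and Theorem \ref{Cross} they converge to a double great sphere. We show that $g(8\pi-|\Sigma|)\to0$, which is a contradiction.

Choose $S$ to minimize $\theta=\sup_\Sigma|z|$. Then $\Sigma$ is thin at scale $1$ with slope $\theta$. By the choice of $S$ and the mean value inequality, the profile $u$ is not identically zero. Also $\int_\Sigma|\nabla z|^2\lesssim\theta^2$.

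By the Gauss--Bonnet theorem, $g\lesssim1+\int_\Sigma|A|^2$. If $|A|\lesssim1/a$ on the $a$-neighborhood $\Omega'$ of a set $\Omega\subset\Sigma$, then
\begin{equation}\label{Genus}
\int_\Omega|A|^2\lesssim1+a^{-2}\int_{\Omega'}|\nabla z|^2.
\end{equation}
To see this, cover $\Omega$ by intrinsic disks of radius comparable to $a$. The estimate is trivial on a disk where the mean of $|\nabla z|^2$ is not small. On the others it follows from elliptic estimates for $z$, whose Hessian is $(e\cdot\nu)A$ minus $z$ times the metric.

Suppose first that $u>0$ everywhere. Proposition \ref{Necks} gives $|A|\lesssim\theta^{-11/10}$, so $g\lesssim\theta^{-1/5}$ by \eqref{Genus}. By \eqref{Deficit} and Lemma \ref{Error}, $8\pi-|\Sigma|\lesssim\theta^2$. The product tends to zero.

Suppose next that $u(x)=0$ for some $x\in S$. As $u$ is Lipschitz, $\Sigma$ is thin about $x$ with slope $\theta$ at scales $r$ tending to zero slowly. Its profile there is a blowup of $u$, and by Proposition \ref{Profile} this is $|\ell|$ with $\ell(0)=0$. Use \eqref{AreaFormula}, Lemma \ref{Error} and Proposition \ref{Profile} (2). A smooth radial cutoff at scale $r$ then has the same integral over $\Sigma$ as over two great spheres through $x$, up to $o(\theta^2r^2)$. So an average of $\delta(x,\cdot)$ is $o(\theta^2)$, and \eqref{Deficit} gives $\int_\Sigma(x\cdot\nu)^2=o(\theta^2)$. In the limit, $x\cdot(\nabla u+u\,\omega)=0$. This says that the extension of $u$ to $\R^3$ which is homogeneous of degree one is constant in the direction $x$. Hence $u=|\ell|$ on the whole sphere.

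After multiplying $\theta$ by a constant we are in case (D). We estimate $\int|A|^2$ in three regions.
\begin{enumerate}
\item Where $\rho\lesssim\lambda$, Propositions \ref{Scale} (3) and \ref{Necks} give $|A|\lesssim\theta^{-11/10}/\lambda$. By \eqref{Genus} this region contributes $O(\theta^{-1/5}/\lambda)$.
\item By Proposition \ref{Scale} (1), the wings in $U_{1/50}(\gamma)$ contribute $O(1/\lambda)$.
\item Outside $U_{1/100}(\gamma)$ the profile is positive, and the contribution is $O(\theta^{-1/5})$ as before.
\end{enumerate}
Thus $g\lesssim\theta^{-1/5}/\lambda$. Since $8\pi-|\Sigma|\lesssim\theta^2\lambda$, we conclude that $g(8\pi-|\Sigma|)\lesssim\theta^{9/5}\to0$.
\end{proof}

\begin{thebibliography}{KKMS}

\bibitem[Al]{Al} W. K. Allard, \emph{An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math. 44 (1986), 1--28.

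\bibitem[AA]{AA} W. K. Allard and F. J. Almgren, \emph{The structure of stationary one dimensional varifolds with positive density}, Invent. Math. 34 (1976), 83--97.

\bibitem[Bi]{Bi} Y. Bi, \emph{Minimal surfaces with density two at infinity}, preprint, arXiv:2611.08212.

\bibitem[Br]{Br} S. Brendle, \emph{Embedded minimal tori in $S^3$ and the Lawson conjecture}, Acta Math. 211 (2013), 177--190.

\bibitem[DDG]{DDG} G. De Philippis, A. De Rosa and F. Ghiraldin, \emph{Rectifiability of varifolds with locally bounded first variation with respect to anisotropic surface energies}, Comm. Pure Appl. Math. 71 (2018), 1123--1148.

\bibitem[DM]{DM} F. Duzaar and G. Mingione, \emph{Gradient estimates via non-linear potentials}, Amer. J. Math. 133 (2011), 1093--1149.

\bibitem[G2]{G2} \emph{Genus two embedded minimal surfaces in $\mathbb S^3$ with bidihedral symmetry}, preprint, arXiv:2612.47274.

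\bibitem[HHT]{HHT} L. Heller, S. Heller and M. Traizet, \emph{Area estimates for high genus Lawson surfaces via DPW}, J. Differential Geom. 124 (2023), 1--35.

\bibitem[Ka1]{Ka1} N. Kapouleas, \emph{Doubling and desingularization constructions for minimal surfaces}, in Surveys in Geometric Analysis and Relativity, Adv. Lect. Math. 20 (2011), 281--325.

\bibitem[Ka2]{Ka2} N. Kapouleas, \emph{Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I}, J. Differential Geom. 106 (2017), 393--449.

\bibitem[KW]{KW} N. Kapouleas and D. Wiygul, \emph{The Lawson surfaces are determined by their symmetries and topology}, J. Reine Angew. Math. 786 (2022), 155--173.

\bibitem[KKMS]{KKMS} M. Karpukhin, R. Kusner, P. McGrath and D. Stern, \emph{Embedded minimal surfaces in $\mathbb S^3$ and $\mathbb B^3$ via equivariant eigenvalue optimization}, preprint, arXiv:2402.13121.

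\bibitem[Kl]{Kl} S. J. Kleene, \emph{Minimal laminations with prescribed convex curvature blowup}, arXiv preprint, 2014.

\bibitem[Ku]{Ku} R. Kusner, \emph{Comparison surfaces for the Willmore problem}, Pacific J. Math. 138 (1989), 317--345.

\bibitem[KLW]{KLW} R. Kusner, Y. L\"u and P. Wang, \emph{The Willmore problem for surfaces with symmetry}, arXiv preprint, 2024.

\bibitem[KLS]{KLS} E. Kuwert, Y. Li and R. Sch\"atzle, \emph{The large genus limit of the infimum of the Willmore energy}, Amer. J. Math. 132 (2010), 37--51.

\bibitem[La]{La} H. B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. (2) 92 (1970), 335--374.

\bibitem[LY]{LY} P. Li and S.-T. Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. 69 (1982), 269--291.

\bibitem[MN]{MN} F. C. Marques and A. Neves, \emph{Min-max theory and the Willmore conjecture}, Ann. of Math. (2) 179 (2014), 683--782.

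\bibitem[MW]{MW} W. H. Meeks III and M. Wolf, \emph{Minimal surfaces with the area growth of two planes: the case of infinite symmetry}, J. Amer. Math. Soc. 20 (2007), 441--465.

\bibitem[MR]{MR} S. Montiel and A. Ros, \emph{Schr\"odinger operators associated to a holomorphic map}, Lecture Notes in Math. 1481 (1991), 147--174.

\bibitem[Tr]{Tr} M. Traizet, \emph{A balancing condition for weak limits of families of minimal surfaces}, Comment. Math. Helv. 79 (2004), 798--825.

\bibitem[Wh]{Wh} B. White, \emph{Currents and flat chains associated to varifolds, with an application to mean curvature flow}, Duke Math. J. 148 (2009), 41--62.

\end{thebibliography}

\end{document}
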